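# Cluster structures on the coordinate rings of quantum symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stability of ıcanonical bases gives the quantized coordinate ring of a symmetric space $K\backslash G$ an integral form and a dual canonical basis. For the group $G$ itself, the dual canonical basis is accompanied by a cluster structure. We prove that, for every involution of a simply connected semisimple group, the quantized coordinate ring of $K\backslash G$ and its classical limit are the upper bounds of an explicit seed. In particular, both are upper cluster algebras whenever $K\backslash G$ has no Hermitian factor of non-tube type.

## 1. Introduction

Let $G$ be a simply connected complex semisimple group and $\mathbf U$ its quantum group. The canonical basis of the modified form of $\mathbf U$ gives, by duality, a basis of the quantized coordinate ring of $G$ [Lus93]. Cluster algebras were introduced in order to describe the multiplicative structure of such bases. Berenstein, Fomin and Zelevinsky [BFZ05] showed that the coordinate rings of double Bruhat cells are upper cluster algebras. The quantum version was conjectured in [BZ05] and proved in [GY20], and the whole group was treated in [QY25]. For unipotent subgroups, the corresponding results are in [GLS11], [GLS13], [GY17] and [GY23].

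Let $K\subset G$ be the fixed subgroup of an involution, and $\mathbf U^\imath\subset\mathbf U$ the associated ıquantum group [Let99], [Kol14]. Bao and Wang [BW18] constructed the ıcanonical bases and conjectured their stability. Watanabe [W23] reduced the conjecture to a property of the $\mathbf U^\imath$-invariant functionals $g_\lambda$ on spherical modules. He established it in real rank one there, and in locally finite type in [W24]. The matrix coefficients of the $g_\lambda$ span the quantized coordinate ring $A$ of $K\backslash G$. Using stability, Bao and Song [BS24] obtained an integral form of $A$ with a dual canonical basis, which specializes to $\mathbb C[K\backslash G]$.

This raises the question whether the cluster structure also extends from groups to symmetric spaces. Besides the diagonal type, an answer is available when the space is a level set of a frozen variable in a unipotent group, as happens for $SL_n/SO_n$ and for spheres. Total positivity on symmetric spaces is studied in [Bao26], but we know of no general construction of cluster structures on them, even at $q=1$.

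We give such a construction. Theorem 4.3.1 attaches an explicit seed to any Satake diagram and any reduced expression of $w_\bullet w_0$. It states that **$A$ is the upper bound of this seed, and $\mathbb C[K\backslash G]$ is its classical upper bound**. If $K\backslash G$ has no Hermitian factor of non-tube type, the seed is a quantum seed in the sense of [BZ05]. Then **$A$ is a quantum upper cluster algebra and $\mathbb C[K\backslash G]$ is an upper cluster algebra**, with frozen variables not inverted (Corollary 4.3.2).

The non-tube factors are those of type AIII/AIV with unequal signature, DIII of odd size, and EIII. For them the seed has more directions than variables, and we prove only the statement about upper bounds. We do not prove that cluster monomials belong to the dual canonical basis, or that the cluster algebra equals its upper cluster algebra.

The argument has three steps. First, inverting the highest weight vectors turns $A$ into a twisted Laurent polynomial ring over a quantum nilradical, whose cluster structure is known; such factorizations are studied in [BeS17]. Second, we compute the poles of the initial cluster variables along the divisors at which the highest weight vectors vanish. The quantum side of this computation follows the idea of Kostant's branching law [Kos04], and uses the presentation of Verma modules in [W24]. Third, we show that regularity along each divisor is governed by one binomial exchange relation, so that the highest weight vectors become *mutable* variables. Clearing poles of cluster variables by monomials appears in [Fra23], where the new variables are frozen. The third step is guided by the description of mutations as blow-ups in [GHK15].

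Section 2 collects the facts on seeds and quantum nilradicals that we need. Section 3 contains the first two steps. In Section 4 we define the seed, carry out the third step, and prove the main theorem.

## 2. Quantum group

This section fixes notation and recalls the cluster structure of a quantum nilradical.

### 2.1. Quantum group

Let $B=TN$ be a Borel subgroup of $G$. Let $X$ be the weight lattice, $X^+$ the set of dominant weights, and $\alpha_i,h_i,\varpi_i$ ($i\in I$) the simple roots, simple coroots and fundamental weights. The invariant form is normalized by $(\alpha_i,\mu)=d_i\langle h_i,\mu\rangle$. For a real number $n$, set $n_+:=\max(n,0)$.

We work over $\mathbb K:=\mathbb C((\hbar))$ with $q:=e^\hbar$, and set $\mathcal R:=\mathbb C[[\hbar]]$. A bar denotes reduction modulo $\hbar$. The algebra $\mathbf U$ has generators $E_i,F_i,K_h$, with $K_i:=K_{d_ih_i}$ and
$$\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=1\otimes F_i+F_i\otimes K_i^{-1}.$$
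Its counit is $\epsilon$, and $T_w$ denotes the braid group operator $T''_{w,1}$ of [Lus93]. Let $\mathbf U^{\ge0}$ be the subalgebra generated by the $E_i$ and $K_h$. For dominant (resp. antidominant) $\lambda$, let $V(\lambda)$ be the simple module of highest (resp. lowest) weight $\lambda$. Let $M(\lambda)$ be the Verma module with highest weight vector $m_\lambda$.

Linear forms on $\mathbf U$ or $\mathbf U^{\ge0}$ are multiplied by convolution, and they form a module algebra under $(u\phi)(u'):=\phi(u'u)$.

### 2.2. Seed

Let $M$ be a lattice with an integral skew-symmetric form $\Lambda$. The quantum torus $\mathcal T$ has $\mathbb K$-basis $\{z^m\mid m\in M\}$, with $z^mz^{m'}=q^{\Lambda(m,m')/2}z^{m+m'}$. A surjective homomorphism $\ell:M\to\mathbb Z$ defines a grading $\mathcal T=\bigoplus_n\mathcal T_{\ell=n}$.

A *direction* is a triple $(\ell,\mathsf y,c)$ with $\ell$ as above, $\mathsf y\in M$ and $c\in\mathcal R^\times$, such that $\Lambda(\mathsf y,\cdot)$ is a nonzero multiple of $\ell$. Then $z^{\mathsf y}$ is a central element of $\mathcal T_{\ell=0}$. Take a monomial $a$ of degree $1$, so that $az^{\mathsf y}=q^dz^{\mathsf y}a$ with $d\ne0$, and set $a':=(1+cz^{\mathsf y})a^{-1}$. Let $\mathcal T(\ell,\mathsf y,c)$ be the algebra generated by $\mathcal T_{\ell=0}$, $a$ and $a'$. Since $aa',a'a\in\mathcal T_{\ell=0}$, we have
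$$\mathcal T(\ell,\mathsf y,c)=\mathcal T_{\ell\ge0}\oplus\bigoplus_{n>0}\mathcal T_{\ell=0}\prod_{r=0}^{n-1}(1+cq^{-rd}z^{\mathsf y})\,a^{-n}.\tag{2.1}$$
This is the intersection of $\mathcal T$ with the adjacent quantum torus, in which $a$ is exchanged for $a'$ [BZ05, Section 5].

A *seed* consists of finitely many directions $(\ell_k,\mathsf y_k,c_k)$, indexed by the *mutable* $k$, and finitely many surjections $\ell_k$, indexed by the *frozen* $k$. Its *upper bound* is
$$\bigcap_{k\text{ frozen}}\mathcal T_{\ell_k\ge0}\ \cap\bigcap_{k\text{ mutable}}\mathcal T(\ell_k,\mathsf y_k,c_k).$$
Its *classical upper bound* is defined in the same way inside $\mathbb C[M]$, with $q=1$ and $\bar c_k$ in place of $c_k$.

We call a seed *standard* if the $\ell_k$ form a basis of $\operatorname{Hom}(M,\mathbb Z)$. The dual basis then gives a cluster of monomials, and $(\ell_l(\mathsf y_k))_{l,k}$ is the exchange matrix. Replacing $(\mathsf y_k,c_k)$ by $(-\mathsf y_k,c_k^{-1})$ if necessary, we obtain a compatible pair. The $\mathsf y_k$ are linearly independent and $\mathcal R^\times$ is divisible, so the $c_k$ can be normalized by rescaling the cluster. Thus a standard seed is a quantum seed in the sense of [BZ05]. Its two upper bounds are the quantum and the classical upper cluster algebra, with frozen variables not inverted ([BZ05, Theorem 5.1], [BFZ05, Section 1], [GY17, Section 2]).

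### 2.3. Quantum nilradical

Let $I_\bullet\subset I$. Let $w_\bullet$ be the longest element of its Weyl group, and $N_\bullet\subset N$ the corresponding subgroup. Let $\mathcal N=\bigoplus_\delta\mathcal N_\delta$ be the graded dual of $\mathbf U^+/\sum_{j\in I_\bullet}E_j\mathbf U^+$. We regard it as an algebra of forms on $\mathbf U^{\ge0}$ by setting $x(K_hu):=x(u)$. Then $\mathcal N_\delta$ has weight $-\delta$.

Fix a reduced expression $w_\bullet w_0=s_{i_1}\cdots s_{i_L}$, and set
$$w_{(k)}:=s_{i_1}\cdots s_{i_k},\qquad\delta_k:=w_{(k-1)}\alpha_{i_k}.$$
The $\delta_k$ are the positive roots not supported on $I_\bullet$. We say that $\delta_k$ *precedes* $\delta_l$ if $k<l$.

A weight $\gamma$ is called *adapted* if $\gamma=w_{(k)}\nu$ for an antidominant $\nu$ and some $0\le k\le L$. In this case
$$(\delta_l,\gamma)\ge0\ \ (l\le k),\qquad(\delta_l,\gamma)\le0\ \ (l>k),\qquad(\alpha_j,\gamma)\le0\ \ (j\in I_\bullet).\tag{2.2}$$
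Let $v_\gamma^*\in V(\nu)^*$ be dual to the canonical basis vector of the extremal weight $\gamma$. By (2.2), the formula $x_\gamma(u):=v_\gamma^*(uv_\nu)$ for $u\in\mathbf U^+$ defines an element of $\mathcal N_{\gamma-\nu}$. Set
$$\nu_k:=-\varpi_{i_k},\qquad\gamma_k:=w_{(k)}\nu_k,\qquad x_k:=x_{\gamma_k}.$$

**Theorem 2.3.1** ([GLS13], [GY17, Theorem 10.1]; for $q=1$, [GLS11], [GY23]). *We have*
$$x_kx_l=q^{(\gamma_k-\nu_k,\ \gamma_l+\nu_l)}x_lx_k\qquad(k\le l).\tag{2.3}$$
*The algebra $\mathcal N$ is the upper bound of a standard seed with cluster $x_1,\dots,x_L$. An index $k$ is frozen if and only if $i_k\notin\{i_{k+1},\dots,i_L\}$, and each $z^{\mathsf y_k}$ has weight $0$. The classical upper bound is $\mathbb C[N_\bullet\backslash N]$, with cluster $\bar x_1,\dots,\bar x_L$.*

The cited papers use the image of $\mathcal N$ under the anti-automorphism induced by $E_i\mapsto E_i$. This exchanges $x_k$ with the usual quantum minor and does not affect the assertion.

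Let $\mathsf x_k\in\mathbb Z^L$ be the exponent of $x_k$. Let $k^-$ be the largest $l<k$ with $i_l=i_k$. If there is none, set $k^-:=0$, $\mathsf x_{k^-}:=0$ and $\gamma_{k^-}:=\nu_k$. The vectors $\xi(\delta_k):=\mathsf x_k-\mathsf x_{k^-}$ form a basis of $\mathbb Z^L$. Since $\gamma_k-\gamma_{k^-}=\delta_k$, the monomial $z^{\xi(\delta_k)}$ has weight $-\delta_k$.

**Lemma 2.3.2.** *We have $\Lambda(\xi(\delta_k),\mathsf x_l)=2(\delta_k,\gamma_l)_+-(\delta_k,\gamma_l-\nu_l)$ for all $k,l$.*

*Proof.* If $k\le l$, then (2.3) gives the value $(\delta_k,\gamma_l+\nu_l)$. Suppose that $k>l$. For both $k'=k$ and $k'=k^-$ we have
$$\Lambda(\mathsf x_{k'},\mathsf x_l)=-(\gamma_l-\nu_l,\ \gamma_{k'}+\nu_k).$$
When $k^-<l$, this follows from (2.3) because $\gamma_{k^-}=w_{(l)}\nu_k$, and hence $(\gamma_{k^-},\gamma_l)=(\nu_k,\nu_l)$. So the value is $-(\delta_k,\gamma_l-\nu_l)$. In both cases the assertion follows from (2.2). ∎

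## 3. ıQuantum group

We now describe the localization of $A$ at its highest weight vectors, and compute the poles of the elements $x_\gamma$.

### 3.1. Quantum symmetric space

Let $(I_\bullet,\tau)$ be an admissible pair [Kol14], and set $I_\circ:=I\setminus I_\bullet$. For $i\in I_\circ$, set
$$\beta_i:=w_\bullet\alpha_{\tau(i)},\qquad\sigma_i:=\alpha_i+\beta_i,\qquad E_{\beta_i}:=T_{w_\bullet}(E_{\tau(i)}).$$
Each $i\in I_\circ$ lies in an irreducible subdiagram of real rank one, which has one of the eight types listed in [W23, Section 3.1]. We call this the *type* of $i$. Three types need separate attention.

- Type AI: $\beta_i=\alpha_i$.
- Type AIII: $\tau(i)\ne i$, $\beta_i=\alpha_{\tau(i)}$ and $(\alpha_i,\beta_i)=0$.
- Type AIV: the subdiagram is of type $A_s$, with $\alpha_i=\varepsilon_1-\varepsilon_2$ and $\beta_i=\varepsilon_2-\varepsilon_{s+1}$.

In the other types, $\tau(i)=i$ and $\beta_i-\alpha_i$ is a nonzero sum of roots $\alpha_j$ with $j\in I_\bullet$. Nodes of type AIV occur exactly in the Hermitian factors of non-tube type. Set $r_i:=2$ in type AI and $r_i:=1$ otherwise.

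Let $\Xi:=\{\nu+w_\bullet\tau\nu\mid\nu\in X\}$ and $\Xi^+:=\Xi\cap X^+$. The lattice $\Xi$ has a basis $\{\omega_i\}$ indexed by the $\tau$-orbits in $I_\circ$ ([Vus74], [Hel84, Chapter V, Section 4]). Here $\omega_i=\varpi_i+\varpi_{\tau(i)}$ in types AI, AIII and AIV, and $\omega_i=\varpi_i$ otherwise. The distinct $\sigma_i$ are linearly independent elements of $\Xi$.

The algebra $\mathbf U^\imath$ is generated by the $E_j,F_j$ ($j\in I_\bullet$), the $K_h$ with $\langle h,\Xi\rangle=0$, and
$$B_i:=F_i+\varsigma_iE_{\beta_i}K_i^{-1}\qquad(i\in I_\circ).$$
We take the parameters $\varsigma_i\in\pm q^{\mathbb Z}$ for which stability holds, as in [W24] and [BS24]. In type AI, $\varsigma_i=q^{-d_i}$, and the eigenvalues of $B_i$ on the simple $U_q(\mathfrak{sl}_2)$-module of dimension $n+1$ are $[n-2r]_i$ for $0\le r\le n$.

**Theorem 3.1.1** ([W24, Section 3.3]).

1. *A highest weight $\mathbf U$-module is generated over $\mathbf U^\imath$ by its highest weight vector.*
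2. *Let $\lambda\in X$, and let $v$ be a vector of a weight $\mathbf U$-module $V$, with weight in $\lambda+\Xi$. If $E_jv=0$ for all $j\in I_\bullet$, then there is a $\mathbf U^\imath$-homomorphism $M(\lambda)\to V$ sending $m_\lambda$ to $v$.*
3. *For $\lambda\in\Xi^+$, there is a $\mathbf U^\imath$-homomorphism $g_\lambda:V(\lambda)\to\mathbb K$ with $g_\lambda(v_\lambda)=1$.*

Let $A$ be the span of the forms $u\mapsto g_\lambda(uv)$, for $\lambda\in\Xi^+$ and $v\in V(\lambda)$. It is a $\mathbf U$-module algebra, and $A=\bigoplus_{\lambda\in\Xi^+}V(\lambda)$. Let $\theta$ be the involution of $G$ given by $(I_\bullet,\tau)$, with $\bar B_i=f_i+\theta(f_i)$. Set $K:=G^\theta$ and $\mathcal X:=K\backslash G$.

**Theorem 3.1.2** ([BS24, Theorem 1]). *Let $A^\circ\subset A$ be the $\mathcal R$-form induced by Lusztig's integral form of the quantized coordinate ring of $G$. Then $A^\circ/\hbar A^\circ=\mathbb C[\mathcal X]$.*

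The subset $\mathcal X_0:=K\backslash KB$ is open, dense and affine. We have $K\cap B=(K\cap T)N_\bullet$, and $\Xi$ is the group of characters of $T$ trivial on $K\cap T$ [Vus74].

### 3.2. Open cell

The forms $\phi$ on $\mathbf U$ with $\phi(bu)=\epsilon(b)\phi(u)$ for all $b\in\mathbf U^\imath$ make up a $\mathbf U$-module algebra containing $A$. Since $\mathbf U=\mathbf U^\imath\mathbf U^{\ge0}$, we may identify such a form with its restriction to $\mathbf U^{\ge0}$.

For $\lambda\in\Xi$, Theorem 3.1.1 (2) with $V=\mathbb K$ gives such a form $t_\lambda$, with $t_\lambda(K_hu)=q^{\langle h,\lambda\rangle}\epsilon(u)$ for $u\in\mathbf U^+$. For $\lambda\in\Xi^+$, it is the highest weight vector of $V(\lambda)\subset A$. We have
$$t_\lambda t_\mu=t_{\lambda+\mu},\qquad t_\lambda x=q^{(\lambda,\delta)}xt_\lambda\quad(x\in\mathcal N_\delta).\tag{3.1}$$
Set $\mathcal A:=\bigoplus_{\lambda\in\Xi}\mathcal Nt_\lambda$. Let $\mathcal A_\xi^n$ be the space of vectors of weight $\xi$ in $\mathcal A$ killed by all $\mathbf U^+_\delta$ with $\operatorname{ht}\delta>n$. It is finite-dimensional, and these spaces span $\mathcal A$.

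**Lemma 3.2.1.** *The summand $V(\lambda)$ of $A$ lies in the sum of the $\mathcal Nt_\mu$ with $\mu\in\lambda-\sum_i\mathbb Z_{\ge0}\sigma_i$. Moreover, $\mathcal A=A[t_\mu^{-1}\mid\mu\in\Xi^+]$. In particular, $\mathcal A$ is a $\mathbf U$-module algebra.*

*Proof.* We have $g_\lambda E_j=g_\lambda F_j=0$ for $j\in I_\bullet$, and $g_\lambda F_i=-\varsigma_ig_\lambda E_{\beta_i}K_i^{-1}$ for $i\in I_\circ$. By induction on height, $g_\lambda$ is supported on the weights in $\lambda-\sum_i\mathbb Z_{\ge0}\sigma_i$. This gives the first assertion.

Next, $\mathcal A_\xi^n$ is the sum of the $\mathcal N_\delta t_{\xi+\delta}$ with $\operatorname{ht}\delta\le n$ and $\xi+\delta\in\Xi$, whereas
$$A\cap\mathcal A^n_\xi=\bigoplus_{\lambda\in\Xi^+,\ \operatorname{ht}(\lambda-\xi)\le n}V(\lambda)_\xi.\tag{3.2}$$
If $\lambda\in\Xi^+$ and $\langle h_i,\lambda\rangle\ge\operatorname{ht}\delta$ for all $i\in I_\circ$, then $\dim V(\lambda)_{\lambda-\delta}=\dim\mathcal N_\delta$. Hence $\mathcal A^n_\xi t_\mu=\mathcal A^n_{\xi+\mu}\subset A$ for sufficiently large $\mu\in\Xi^+$. The last assertion follows from the twisted Leibniz rule applied to $t_\mu t_\mu^{-1}=1$. ∎

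Let $\mathcal A^\circ\subset\mathcal A$ consist of the elements whose components in $\mathcal N$ take values in $\mathcal R$ on the divided power form of $\mathbf U^+$. Its reduction is $\mathbb C[\mathcal X_0]$. Since $\mathbb C[\mathcal X]\to\mathbb C[\mathcal X_0]$ is injective, we have $A^\circ=A\cap\mathcal A^\circ$.

### 3.3. Nilpotency

For $i\in I_\circ$, define a list of roots
$$R_i:=\begin{cases}(\sigma_i)&\text{if $i$ is of type AIV and $\beta_i$ precedes $\alpha_i$},\\(\alpha_i,\beta_i)&\text{otherwise}.\end{cases}$$
In type AI, the root $\alpha_i$ is listed twice. For an adapted weight $\gamma$, set
$$o_i(\gamma):=\sum_{\delta\in R_i}\langle\delta^\vee,\gamma\rangle_+.$$

Until the end of this section, fix $i\in I_\circ$ and an adapted weight $\gamma=w_{(k)}\nu$, and write
$$p:=\langle h_i,\gamma\rangle,\qquad p':=\langle\beta_i^\vee,\gamma\rangle,\qquad n:=o_i(\gamma)-p.$$
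The vector $v_\gamma^*$ is extremal of weight $-\gamma$ in the $\mathbf U$-module $V(\nu)^*$. By (2.2), it is killed by the $E_j$ with $j\in I_\bullet$. In type AI, we have $n=|p|$.

**Lemma 3.3.1.** *If $i$ is not of type AI, then $B_i^{n+1}v_\gamma^*=0$ and $\bar B_i^{\,n}\bar v_\gamma^*\neq0$.*

*Proof.* Consider the subspace of $V(\nu)^*$ killed by all $E_j$ with $j\in I_\bullet$. It is stable under $F_i$. It is also stable under $E_{\beta_i}$, which commutes with each $T_{w_\bullet}(F_j)$ and hence with each $E_j$ up to a scalar. The commutator $[F_i,E_{\beta_i}]$ lies in $\mathbf U^+_{\beta_i-\alpha_i}\mathbf U^0$, so it vanishes on this subspace. Therefore $B_i^{m}v_\gamma^*$ is a linear combination of the vectors
$$F_i^rE_{\beta_i}^sv_\gamma^*=E_{\beta_i}^sF_i^rv_\gamma^*\qquad(r+s=m).$$
These have distinct weights, and at $\hbar=0$ all the coefficients are nonzero.

Suppose that $R_i=(\alpha_i,\beta_i)$, so that $n=(-p)_++p'_+$. As $\gamma$ is extremal, the vector above vanishes if $r>(-p)_+$ or $s>p'_+$. This gives the first assertion. It remains to see that the vector with $r=(-p)_+$ and $s=p'_+$ is nonzero modulo $\hbar$. This is clear if $(\alpha_i,\beta_i)=0$. Otherwise $\alpha_i$ precedes $\beta_i$. In type AIV this holds by the definition of $R_i$. When $\tau(i)=i$, it holds because each $w_{(l)}^{-1}$ keeps the $\alpha_j$ ($j\in I_\bullet$) positive. Then (2.2) gives $rs=0$, and the claim follows.

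Suppose that $R_i=(\sigma_i)$. By (2.2), $p\le0$ or $p'\ge0$, so $n=\max(0,-p,p')$. Let $(\eta_1,\dots,\eta_{s+1})$ be the coordinates of $-\gamma$ for the subdiagram of type $A_s$; then $\eta_2\ge\dots\ge\eta_s$. The vector $v_\gamma^*$ is extremal in the module it generates over this subdiagram. So all weights of that module have coordinates at most
$$\max(\eta_1,\eta_2,\eta_{s+1})=\eta_2+n.$$
Both $F_i$ and $E_{\beta_i}$ raise the second coordinate by one, which gives the first assertion. Finally, one of $F_i^nv_\gamma^*$ and $E_{\beta_i}^nv_\gamma^*$ is nonzero modulo $\hbar$. ∎

**Proposition 3.3.2.** *If $\lambda\in\Xi$ and $\langle h_i,\lambda\rangle\ge o_i(\gamma)$, then a power of $F_i$ kills $x_\gamma t_\lambda$.*

*Proof.* Set $\lambda':=\lambda-\gamma$ and $n':=\langle h_i,\lambda'\rangle\ge n$. By Theorem 3.1.1 (2), there is a $\mathbf U^\imath$-homomorphism $\psi:M(\lambda')\to V(\nu)^*$ with $\psi(m_{\lambda'})=v_\gamma^*$. Since $\mathbf U^\imath$ is a right coideal, the form $\phi(m\otimes v):=\psi(m)(v)$ on $M(\lambda')\otimes V(\nu)$ is $\mathbf U^\imath$-invariant. Evaluating on $\mathbf U^{\ge0}$, we see that
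$$u\mapsto\phi\big(u(m_{\lambda'}\otimes v_\nu)\big)$$
is a nonzero multiple of $x_\gamma t_\lambda$.

We claim that $\psi$ kills the singular vector $F_i^{n'+1}m_{\lambda'}$. If $i$ is not of type AI, this vector equals $B_i^{n'+1}m_{\lambda'}$, and Lemma 3.3.1 applies. In type AI it equals $\prod_{r=0}^{n'}(B_i-[n'-2r]_i)\,m_{\lambda'}$. Indeed, the latter vector lies in the span of the $F_i^sm_{\lambda'}$ with $s\le n'+1$, has leading coefficient $1$, and vanishes in the simple $U_q(\mathfrak{sl}_2)$-quotient. The product kills $v_\gamma^*$, because $v_\gamma^*$ generates a simple $U_q(\mathfrak{sl}_2)$-module of dimension $|p|+1$, and $n'-|p|$ is even and nonnegative.

By Theorem 3.1.1 (1), $\psi$ kills the whole submodule generated by this singular vector. In the tensor product of the quotient with $V(\nu)$, a power of $F_i$ kills $m_{\lambda'}\otimes v_\nu$. ∎

### 3.4. Colors

The prime divisors of $\mathcal X$ lying outside $\mathcal X_0$ are called *colors*. Let $P_i\supset B$ be the minimal parabolic subgroup of $i$. Let $\mathcal D_i$ be the set of colors not stable under $P_i$, that is, meeting $K\backslash KP_i$. No color is $G$-stable, and $KP_j=KB$ for $j\in I_\bullet$. So every color belongs to some $\mathcal D_i$ with $i\in I_\circ$. In type AIII, $K$ contains a diagonal $SL_2$ for the pair $\{i,\tau(i)\}$. Hence $KP_i=KP_{\tau(i)}$ and $\mathcal D_i=\mathcal D_{\tau(i)}$.

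**Lemma 3.4.1.** *For $D\in\mathcal D_i$ and $\lambda\in\Xi$, we have*
$$\operatorname{ord}_D(\bar x_\gamma\bar t_\lambda)=\frac{\langle h_i,\lambda\rangle-o_i(\gamma)}{r_i}.$$
*The set $\mathcal D_i$ has one or two elements, and it has one unless $i$ is of type AI and $\alpha_i\in\Xi$.*

*Proof.* Let $SL_2\subset G$ be the subgroup of $\alpha_i$. The map $SL_2\times B\to K\backslash KP_i$, $(g,b)\mapsto Kgb$, is smooth and surjective, so orders can be computed after pulling back. Let $(g_1,g_2)$ be the first column of $g$. Suppose that $\kappa\in K$ is such that $b':=\kappa^{-1}g\in B$. Then
$$(\bar x_\gamma\bar t_\lambda)(Kgb)=(b'b)^{\lambda-\gamma}\,(\kappa\bar v_\gamma^*)(gb\,\bar v_\nu).\tag{3.3}$$
Since $B\bar v_\nu$ spans the module, no nonzero linear form vanishes on all the $gb\,\bar v_\nu$ with $g$ fixed.

Suppose that $i$ is not of type AI. Then $[f_i,\theta(f_i)]=0$: this element is negated by $\theta$ and has weight $\beta_i-\alpha_i$, while $\theta$ fixes the root spaces supported on $I_\bullet$. So for $g_1\ne0$ we may take $\kappa=\exp\big((g_2/g_1)\bar B_i\big)$, and then $b'^{\,\lambda-\gamma}=g_1^{\langle h_i,\lambda\rangle-p}$. By Lemma 3.3.1, $\kappa\bar v_\gamma^*$ is a polynomial of degree exactly $n$ in $g_2/g_1$. Thus (3.3) has order $\langle h_i,\lambda\rangle-p-n$ along the irreducible divisor $g_1=0$. Taking $\gamma=0$ shows that this divisor is the preimage of the complement of $\mathcal X_0$.

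Suppose that $i$ is of type AI. For $\rho^2:=g_1^2-g_2^2\neq0$ we may take
$$\kappa=\rho^{-1}\begin{pmatrix}g_1&g_2\\g_2&g_1\end{pmatrix}.$$
Then $b'^{\,\lambda-\gamma}=\rho^{\langle h_i,\lambda\rangle-p}$, and $\rho^{|p|}\kappa\bar v_\gamma^*$ is a nowhere vanishing polynomial function on $SL_2$. Thus (3.3) has order $(\langle h_i,\lambda\rangle-p-|p|)/2$ along each of the two divisors $g_1=\pm g_2$. If $\alpha_i\notin\Xi$, then some $t\in K\cap T$ has $\alpha_i(t)=-1$, because $2\alpha_i\in\Xi$. The map $(g,b)\mapsto(tgt^{-1},tb)$ exchanges the two divisors, so they have the same image. ∎

## 4. Cluster structure

We define the seed, determine the elements of its quantum torus that are regular along a color, and deduce the main theorem.

### 4.1. The seed

Set $M:=\mathbb Z^L\oplus\Xi$. By (2.3) and (3.1), the $x_k^{\pm1}$ and the $t_\lambda$ generate a quantum torus $\mathcal T\supset\mathcal A$ on the lattice $M$. Here $\Lambda(\lambda,\mathsf x_l)=(\lambda,\gamma_l-\nu_l)$ and $\Lambda(\Xi,\Xi)=0$.

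Extend the $\ell_k$ ($1\le k\le L$) of Theorem 2.3.1 by zero on $\Xi$. Since the $z^{\mathsf y_k}$ have weight $0$, the triples $(\ell_k,\mathsf y_k,c_k)$ remain directions. They form a seed on $M$, whose upper bound is $\mathcal A$ and whose classical upper bound is $\mathbb C[\mathcal X_0]$.

For $i\in I_\circ$, define $\ell_i:M\to\mathbb Z$ and $\mathsf y_i\in M$ by
$$\ell_i(\lambda):=\frac{\langle h_i,\lambda\rangle}{r_i},\qquad\ell_i(\mathsf x_k):=-\frac{o_i(\gamma_k)}{r_i},\qquad\mathsf y_i:=\Big(\sum_{\delta\in R_i}\xi(\delta),\ \sigma_i\Big).\tag{4.1}$$
Then $\ell_i(\omega_i)=1$, and $z^{\mathsf y_i}$ has weight $0$. Let $\mathsf z_i:=\mathsf y_i/2$ if $i$ is of type AI and $\alpha_i\in\Xi$, and $\mathsf z_i:=\mathsf y_i$ otherwise. This is a primitive vector of $M$.

**Lemma 4.1.1.**

1. *We have $\Lambda(\mathsf y_i,\cdot)=-2d_ir_i\ell_i$.*
2. *If $z^m$ has weight $0$ and $\Lambda(m,\ker\ell_i)=0$, then $m\in\mathbb Z\mathsf z_i$.*

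*Proof.* The roots in $R_i$ have the same length as $\alpha_i$, and their sum is $\sigma_i$. By Lemma 2.3.2,
$$\Lambda(\mathsf y_i,\mathsf x_l)=2\sum_{\delta\in R_i}(\delta,\gamma_l)_+=2d_io_i(\gamma_l).$$
For $\lambda\in\Xi$, we have $\Lambda(\mathsf y_i,\lambda)=-(\sigma_i,\lambda)=-2d_i\langle h_i,\lambda\rangle$. This proves (1).

By (1), assertion (2) follows once we know that $m\mapsto\Lambda(m,\cdot)$ is injective on exponents of weight $0$. Let $m=\big(\sum_kn_k\xi(\delta_k),\lambda\big)$ lie in the kernel, with $\sum_kn_k\delta_k=\lambda$. Then $0=\Lambda(m,\lambda)=-(\lambda,\lambda)$, so $\lambda=0$. Lemma 2.3.2 and (2.2) now give
$$0=\Lambda(m,\mathsf x_l)=2\sum_{k\le l}n_k(\delta_k,\gamma_l)\qquad(1\le l\le L).$$
Since $(\delta_l,\gamma_l)=d_{i_l}\ne0$, all the $n_k$ vanish. ∎

### 4.2. Regularity along a color

The algebra $A$ has no valuation attached to a color, so we localize $\hbar$-adically. In $A^\circ/\hbar^nA^\circ$ every inner derivation is nilpotent. Hence the elements with nonzero reduction form an Ore set, and so do those whose reduction does not vanish on a given color $D$. Let $\mathcal F^\circ\supset\mathcal O_D^\circ$ be the inverse limits over $n$ of the corresponding localizations.

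These algebras are $\hbar$-adically complete and torsion free, with reductions $\mathbb C(\mathcal X)$ and $\mathcal O_{\mathcal X,D}$. In each, an element is invertible if and only if its reduction is. Moreover, $\mathcal O_D^\circ\cap\hbar\mathcal F^\circ=\hbar\mathcal O_D^\circ$. The action of $T$ and the skew derivations $F_i$ extend to both algebras.

Set $\mathcal F:=\mathcal F^\circ[\hbar^{-1}]$ and $\mathcal O_D:=\mathcal O_D^\circ[\hbar^{-1}]$. The division ring $\mathcal F$ contains $\mathcal A$ and $\mathcal T$, and $\mathcal T\cap\mathcal F^\circ$ is the $\mathcal R$-span of the monomials.

**Lemma 4.2.1.** *We have $A=\mathcal A\cap\bigcap_D\mathcal O_D$, where $D$ runs over all colors.*

*Proof.* The right-hand side is $T$-stable. Let $V$ be its intersection with $\mathcal A_\xi^n$. The reductions of the elements of $V\cap\mathcal A^\circ$ form a complex vector space of dimension $\dim V$. They are regular on $\mathcal X_0$ and along every color, hence on $\mathcal X$. They have weight $\xi$, and they are killed by all monomials of degree greater than $n$ in the $e_i$. Since $\mathbb C[\mathcal X]$ has the same highest weights as $A$, the dimension of $V$ is at most that of (3.2). As $V$ contains (3.2), the two spaces coincide. ∎

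**Lemma 4.2.2.** *Let $D\in\mathcal D_i$. If $\ell_i(m)\ge0$, then $z^m\in\mathcal O_D^\circ$, and its reduction has order $\ell_i(m)$ along $D$.*

*Proof.* The order is given by Lemma 3.4.1. We next show that an element $y\in\mathcal F^\circ$ killed by a power of $F_i$ belongs to $\mathcal O_D^\circ$. If not, we can write $y=y_0+\hbar^ny_1$, where $y_0\in\mathcal O_D^\circ$ and $\bar y_1$ has a pole along $D$. As $D$ is stable under $B$ but not under $P_i$, the vector field $f_i$ is transversal to $D$ at a general point. So every $f_i^r\bar y_1$ has a pole along $D$. Hence $F_i^ry\notin\mathcal O_D^\circ$ for all $r$, a contradiction.

By Proposition 3.3.2, $\mathcal O_D^\circ$ therefore contains $t_{\omega_i}$, and all the $t_\lambda$ and $x_kt_\lambda$ of $\ell_i$-degree $0$. The elements of degree $0$ are invertible in $\mathcal O_D^\circ$, since their reductions have order $0$. Their exponents generate $\ker\ell_i$, and the assertion follows. ∎

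**Proposition 4.2.3.** *Let $D\in\mathcal D_i$. There is $\vartheta_D\in\mathcal R^\times$ such that $\mathcal T\cap\mathcal O_D=\mathcal T(\ell_i,\mathsf z_i,-\vartheta_D^{-1})$.*

*Proof.* Set $\mathcal E:=\mathcal T\cap\mathcal O_D$, $a:=t_{\omega_i}$ and $\zeta:=z^{\mathsf z_i}$. By Lemma 4.1.1 (1), $\zeta\in\mathcal T_{\ell_i=0}$ and $a\zeta=q^d\zeta a$ with $d\neq0$. By Lemma 4.2.2, $\mathcal E\supset\mathcal T_{\ell_i\ge0}$.

The algebra $\mathcal E$ is stable under $T$ and under conjugation by the monomials of degree $0$. These operators are diagonal in the monomial basis. By Lemma 4.1.1 (2), their joint eigenspaces are the spaces $\mathbb K[\zeta^{\pm1}]z^m$. Hence
$$\mathcal E\text{ is spanned by elements of the form }f(\zeta)z^m.\tag{4.2}$$

*Step 1: there is a nonzero $f$ with $f(\zeta)\in\mathcal O_Da$.* Suppose that $\mathcal E=\mathcal T_{\ell_i\ge0}$. Consider the lowest weight vector of $V(\lambda)\subset A\subset\mathcal E$, where $\lambda=\omega_i$. Its component in $\mathcal Nt_\lambda$ also lies in $\mathcal T_{\ell_i\ge0}\subset\mathcal O_D$. This component is a nonzero multiple of $x_\lambda t_\lambda$, where $\lambda=w_{(L)}(w_0\lambda)$ is adapted. But $o_i(\lambda)=2\langle h_i,\lambda\rangle$, so Lemma 3.4.1 shows that $\bar x_\lambda\bar t_\lambda$ has a pole along $D$. This is a contradiction.

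So $\mathcal E$ contains some nonzero $f(\zeta)z^m$ with $\ell_i(m)<0$. Multiplying on the right by a monomial of nonnegative degree, we obtain $f(\zeta)a^{-1}\in\mathcal E$.

*Step 2: there is $\vartheta\in\mathcal R^\times$ with $\zeta-\vartheta\in\mathcal O_D^\circ a$.* Since $\bar a$ is a uniformizer of $\mathcal O_{\mathcal X,D}$, the left module $Q:=\mathcal O_D^\circ/\mathcal O_D^\circ a$ is torsion free and $\hbar$-adically separated, and $Q/\hbar Q=\mathbb C(D)$. Reduction gives a homomorphism $\operatorname{End}(Q)\to\mathbb C(D)$ with kernel $\hbar\operatorname{End}(Q)$.

Suppose that $\varphi\in\operatorname{End}(Q)$ is algebraic over $\mathbb K$. Then it satisfies a polynomial over $\mathcal R$ that is nonzero modulo $\hbar$. So its reduction is algebraic over $\mathbb C$, hence a constant $\vartheta_0$. The endomorphism $(\varphi-\vartheta_0)/\hbar$ is again algebraic over $\mathbb K$. Repeating this argument shows that $\varphi\in\mathcal R$.

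Right multiplication by $\zeta$ is an endomorphism of $Q$, and it is algebraic by Step 1. Hence it is a scalar $\vartheta$. This scalar is a unit because $\zeta$ is.

*Step 3: $b:=(\zeta-\vartheta)a^{-1}$ is invertible in $\mathcal O_D^\circ$.* We have $ab-ba=(q^d-1)\zeta$, which is $\hbar$ times a unit. If $b$ were not invertible, then $b=ab_1+\hbar b_2$ with $b_1,b_2\in\mathcal O_D^\circ$. All commutators are divisible by $\hbar$, so
$$[a,b]=a[a,b_1]+\hbar[a,b_2]\in\hbar(a\mathcal O_D^\circ+\hbar\mathcal O_D^\circ).$$
This is a contradiction.

*Step 4: conclusion.* By Step 2, $\mathcal E$ contains the algebra $\mathcal E':=\mathcal T(\ell_i,\mathsf z_i,-\vartheta^{-1})$, which is generated by $\mathcal T_{\ell_i=0}$, $a$ and $b$. By (4.2), it remains to show that $f(\zeta)a^{-n}\in\mathcal E$ implies $f(\zeta)a^{-n}\in\mathcal E'$. We use induction on $n$, the case $n\le0$ being clear.

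For $n\geq1$, both $f(\zeta)$ and $f(\zeta)-f(\vartheta)$ lie in $\mathcal O_Da$. Since $a^{-1}\notin\mathcal O_D$, we get $f(\vartheta)=0$. As $b$ commutes with $\zeta$ up to a scalar, we can write
$$f(\zeta)a^{-n}=b\,f_1(\zeta)a^{-(n-1)}$$
for a Laurent polynomial $f_1$. By Step 3, $f_1(\zeta)a^{-(n-1)}\in\mathcal E$, and the induction hypothesis applies. ∎

**Proposition 4.2.4.** *For each $i\in I_\circ$, there is $c_i\in\mathcal R^\times$ such that*
$$\mathcal T\cap\bigcap_{D\in\mathcal D_i}\mathcal O_D=\mathcal T(\ell_i,\mathsf y_i,c_i).$$

*Proof.* If $\mathsf z_i=\mathsf y_i$, then $\mathcal D_i$ has one element by Lemma 3.4.1, and Proposition 4.2.3 applies.

Otherwise $i$ is of type AI and $\alpha_i\in\Xi$. Since $\alpha_i=\sigma_i/2$, there is a character $\chi:\Xi\to\mathbb C^\times$ that is trivial on all the $\sigma_l$ and has $\chi(\alpha_i)=-1$. Let it act on $\mathcal Nt_\lambda$ by $\chi(\lambda)$. By Lemma 3.2.1, this automorphism of $\mathcal A$ acts by a scalar on each $V(\lambda)\subset A$. So it preserves $A^\circ$, induces a $G$-automorphism of $\mathcal X$, and permutes $\mathcal D_i$.

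It sends $z^{\mathsf z_i}$ to $-z^{\mathsf z_i}$. Hence $\mathcal D_i$ consists of two colors, whose constants are $\vartheta$ and $-\vartheta$. For each $n$, the two polynomials that they contribute to (2.1) are coprime. Therefore the intersection is $\mathcal T(\ell_i,2\mathsf z_i,-\vartheta^{-2})$. ∎

### 4.3. Main theorem

Let $I^\flat$ be obtained from $I_\circ$ by omitting one node from each $\tau$-orbit of type AIII. Let $\mathbf s$ be the seed on $M$ obtained from that of Theorem 2.3.1 by adding the directions $(\ell_i,\mathsf y_i,c_i)$ for $i\in I^\flat$. These are given by (4.1) and Proposition 4.2.4.

**Theorem 4.3.1.** *For every admissible pair of finite type and every reduced expression of $w_\bullet w_0$, the algebra $A$ is the upper bound of $\mathbf s$, and $\mathbb C[K\backslash G]$ is its classical upper bound.*

*Proof.* Every color belongs to $\mathcal D_i$ for some $i\in I^\flat$. By Lemma 4.2.1 and Proposition 4.2.4,
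$$A=\mathcal A\cap\bigcap_{i\in I^\flat}\mathcal T(\ell_i,\mathsf y_i,c_i).$$
Since $\mathcal A$ is the upper bound of the remaining part of $\mathbf s$, the first assertion follows.

The divisibility conditions in (2.1) involve polynomials over $\mathcal R$ whose extreme coefficients are units. So they survive reduction modulo $\hbar$. By Theorem 3.1.2, $\mathbb C[\mathcal X]$ is therefore contained in the classical upper bound.

Conversely, the classical upper bound lies in $\mathbb C[\mathcal X_0]$. For $D\in\mathcal D_i$, it also lies in the algebra generated by the reductions of $t_{\omega_i}$, of $(1+c_iz^{\mathsf y_i})t_{\omega_i}^{-1}$ and of the monomials of $\ell_i$-degree $0$. These three kinds of elements belong to $\mathcal O_D\cap\mathcal F^\circ=\mathcal O_D^\circ$. Hence every element of the classical upper bound is regular along each color, and so is regular on $\mathcal X$. ∎

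**Corollary 4.3.2.** *Suppose that $K\backslash G$ has no Hermitian factor of non-tube type. Then $A$ is a quantum upper cluster algebra and $\mathbb C[K\backslash G]$ is an upper cluster algebra, with frozen variables not inverted. Up to scalars, an initial cluster consists of*
$$a_i:=t_{\omega_i}\quad(i\in I^\flat),\qquad\tilde x_k:=x_k\prod_{i\in I^\flat}a_i^{\,o_i(\gamma_k)/r_i}\quad(1\le k\le L).$$
*All the $a_i$ are mutable, and $\tilde x_k$ is frozen if and only if $i_k\notin\{i_{k+1},\dots,i_L\}$. Up to the signs of its columns, the exchange matrix is $(\ell_l(\mathsf y_k))$, where $k$ and $l$ range over the mutable indices and all indices of $\mathbf s$, respectively.*

*Proof.* No node is of type AIV, so $\{\omega_i\mid i\in I^\flat\}$ is a basis of $\Xi$ with $\ell_i(\omega_l)=\delta_{i,l}$. Hence the exponents of the displayed monomials form the basis of $M$ dual to the $\ell_k$ and $\ell_i$. Thus $\mathbf s$ is standard, and the assertion follows from Theorem 4.3.1 and Subsection 2.2. ∎

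**Remark 4.3.3.** The polynomial $f$ in Step 1 of Proposition 4.2.3 can be taken over $\mathbb C(q^{1/2})$, because the lowest weight vector used there is defined over this field. So the $c_i$ are algebraic over $\mathbb C(q)$, and both results descend to the algebraic closure of $\mathbb C(q)$.

**Example 4.3.4.** Identify $SO_3\backslash SL_3$ with the variety of symmetric matrices $(s_{ij})$ of determinant $1$, and take the reduced expression $s_1s_2s_1$. Up to scalars, the classical cluster is
$$a_1=s_{11},\quad a_2=\Delta_{12,12},\quad\tilde x_1=s_{12},\quad\tilde x_2=s_{13},\quad\tilde x_3=\Delta_{12,23},$$
with $\tilde x_2$ and $\tilde x_3$ frozen. Formula (4.1) and Theorem 2.3.1 give the exchange relations
$$a_1a_1'=\tilde x_1^2+a_2,\qquad a_2a_2'=\tilde x_1^2+a_1\tilde x_3^2,\qquad\tilde x_1\tilde x_1'=a_1\tilde x_3+a_2\tilde x_2.$$
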